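\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\G{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\Ql{\overline{\Q}_\ell}
\def\cT{\mathcal{T}}
\def\cL{\mathcal{L}}
\def\cF{\mathcal{F}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\pH{{}^{\mathfrak p}\!H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Ranks in Kummer towers in positive characteristic]
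{On Mordell--Weil ranks in Kummer towers in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank of an abelian variety over $\overline{\F}_p(t)$ can grow without
bound over the fields $\overline{\F}_p(t^{1/n})$, which never happens in
characteristic zero. We prove that finite fields are the only source of such
growth. If $k$ is algebraically closed of characteristic $p$ and $A/k(t)$ has
unbounded rank over the fields $k(t^{1/n})$ then, after a rescaling of $t$, an
isogeny factor of $A$ is defined over $\overline{\F}_p(t)$. We also treat the
towers obtained by extracting roots of finitely many functions on any curve.
These include the maximal tame abelian extension of $k(t)$ unramified outside
a finite set. The proofs rest on the convolution of perverse sheaves on
$\G_m$, and on the fact that the characters which escape generic vanishing lie
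in finitely many proper torsion cosets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $k$ be an algebraically closed field and $A$ an abelian variety over
$k(t)$. By the Lang--N\'eron theorem, each of the groups $A(k(t^{1/n}))$ is
finitely generated modulo its constant part. Silverman~\cite{Si00,Si04}
studied how the rank varies in this and other abelian towers, and
Ellenberg~\cite[Question~1]{El} asked under what circumstances the group of
points of an elliptic curve over a whole tower is finitely generated.

In characteristic zero the abelian case has recently been settled by Dolce and
Tropeano~\cite{DT}: the rank is bounded in every tower of abelian covers with
fixed branch locus. Their proof compares the crystalline Frobenius with the
Hodge filtration, and they point out that the hypothesis on the characteristic
is essential.

Indeed, in characteristic $p$ unbounded ranks were found by Tate and
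Shafarevich~\cite{TS} for isotrivial elliptic curves and by
Ulmer~\cite{Ul02} for non-isotrivial ones; see also Berger~\cite{Be08}. For
example, if $p$ is odd then the Legendre curve
\begin{equation}
\label{eq:Legendre}
y^2=x(x+1)(x+t)
\end{equation}
has rank $n-2$ over $\overline{\F}_p(t^{1/n})$ whenever $n=p^a+1$, $a\ge1$,
see~\cite{Ul14}. In the opposite direction, boundedness in characteristic $p$
has been proved for particular families~\cite{Be11,Ul07}, and in
$\Z_\ell$-towers under a hypothesis on a Galois action~\cite{El}. We know of
no general result.

The Manin--Mumford conjecture behaves in a similar way. It fails over
$\overline{\F}_p$, but all of its failures in characteristic $p$ come from
finite fields~\cite{PR}. In this paper we establish the same dichotomy for
Mordell--Weil ranks in Kummer towers. It holds for abelian varieties of any
dimension and for every $p$, and wild ramification of the abelian variety is
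allowed.

\subsection{Conventions and notation}

We fix distinct primes $p$ and $\ell$ and write $\F=\overline{\F}_p$. The
letter $k$ denotes an algebraically closed field containing $\F$, and $K=k(C)$
is the function field of a smooth projective connected curve over $k$. For an
abelian variety $A/K$ and a finite extension $L/K$ we put
$$
r(A,L)=\operatorname{rank}\bigl(A(L)/\Tr_{L/k}(A)(k)\bigr).
$$
We refer to~\cite{Co} for Chow's trace $\Tr$ and for the Lang--N\'eron
theorem. Purely inseparable extensions of $L$ do not change $r(A,L)$.

Let $\Lambda\subseteq K^*$ be a subgroup containing $k^*$ such that
$\Lambda/k^*$ is finitely generated. The \emph{Kummer tower} $K_\Lambda$ is
the field generated over $K$ by the $n$-th roots of the elements of $\Lambda$,
for all $n$ prime to $p$.

\begin{definition}
Let $A$ be an abelian variety over a field $L$, and let $L_0\subseteq L$ be a
subfield. We say that $A$ \emph{has a factor over $L_0$} if there are an
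abelian variety $B/L_0$ and a nonzero homomorphism $B_L\to A$.
\end{definition}

All sheaves have coefficients in $\Ql$. A sheaf over a function field is
called pure if it extends to a pure sheaf on a model over a finite field. As
all our fields contain $\F$, we omit Tate twists.

\subsection{Our results: the tower $k(t^{1/n})$}

Replacing $t$ by $ct$, $c\in k^*$, does not change the fields $k(t^{1/n})$.
Hence every example over $\F(t)$ gives one over $\F(ct)$. Our first result,
proved in Section~\ref{sec:line}, says that there are no others.

\begin{theorem}
\label{thm:line}
Let $A$ be an abelian variety over $k(t)$ which has no factor over $\F(ct)$
for any $c\in k^*$. Then the ranks $r\bigl(A,k(t^{1/n})\bigr)$, $n\ge1$, are
bounded.
\end{theorem}

For elliptic curves we obtain finite generation.

\begin{corollary}
\label{cor:elliptic}
Let $E/k(t)$ be a non-isotrivial elliptic curve which is not defined over
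$\F(ct)$ for any $c\in k^*$. Then the group
$$
\bigcup_{p\nmid n}E\bigl(k(t^{1/n})\bigr)
$$
is finitely generated. This applies in particular if $E$ has bad reduction at
two points of $k^*$ whose ratio is transcendental over $\F_p$.
\end{corollary}

For instance, for odd $p$ the deformation $y^2=x(x+1)(x+t+\lambda t^2)$
of~\eqref{eq:Legendre} has bad reduction at the two roots of
$\lambda t^2+t-1$. So its group of points over the tower is finitely generated
as soon as $\lambda$ is transcendental.

\subsection{Our results: general Kummer towers}

Theorem~\ref{thm:line} is a special case of the following result, which is
proved in Section~\ref{sec:main}.

\begin{theorem}
\label{thm:main}
Let $A/K$ be an abelian variety. Suppose that $r(A,L)$ is unbounded as $L$
runs through the finite subextensions of $K_\Lambda/K$. Then there are a
nonconstant function $g\in\Lambda$ and a subfield $K_0\subseteq K_\Lambda$,
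finite over $\F(g)$, such that $A_{K_\Lambda}$ has a factor over $K_0$.
\end{theorem}

If $K=k(t)$ and $\Lambda$ is the group of $S$-units, for a finite set $S$ of
places, then $K_\Lambda$ is the maximal tamely ramified abelian extension of
$k(t)$ unramified outside $S$. So for $C=\PP^1$ Theorem~\ref{thm:main} is the
counterpart in characteristic $p$ of the rank bound
of~\cite[Theorem~A]{DT} for tame covers. Here are two simple cases in which
the exception cannot occur.

\begin{corollary}
\label{cor:criteria}
The ranks $r(A,L)$ are bounded in $K_\Lambda/K$ in each of the following
cases:
\begin{itemize}
\item[\bf i.] $A_{\overline K}$ has no factor over a subfield of
transcendence degree at most one over $\F_p$;
\item[\bf ii.] $A$ is an elliptic curve, and $j(A)$ and $g$ are algebraically
independent over $\F_p$ for every nonconstant $g\in\Lambda$.
\end{itemize}
\end{corollary}

The method is different from that of~\cite{DT}. A new point in the tower gives
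a class in a twisted cohomology group, and this class has a finite orbit under
the Galois group of the constant field. For a general twist we show that the
Galois invariants in certain tensor powers are stable under the Tannakian
group attached to convolution. This idea is due to Lawrence and
Sawin~\cite{LS}, who used it to obtain big monodromy for subvarieties of
abelian varieties; see also~\cite{JKLM} and, for tori,~\cite{Ji}. We need a
version in characteristic $p$ in which the exceptional twists lie in finitely
many torsion cosets. We also have to work without any assumption on the
Tannakian group. For this we use Jordan's theorem (Lemma~\ref{lem:group}) and
a criterion for descent to $\F$ (Lemma~\ref{lem:descent}).

\section{Preliminaries}

\subsection{Convolution on the multiplicative group}

Let $\Omega\supseteq\F$ be algebraically closed. A perverse sheaf on
$\G_{m,\Omega}$ is \emph{negligible} if its Euler characteristic is zero. Let
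$\cT(\Omega)$ be the category of perverse sheaves on $\G_{m,\Omega}$ modulo
the negligible ones. Its simple objects are the simple perverse sheaves which
are not negligible.

By Gabber and Loeser~\cite[\S3.7]{GL}, convolution makes $\cT(\Omega)$ a
Tannakian category. The product $M*M'$ is represented by $\pH^0(M*_!M')$, and
the other perverse cohomology sheaves of $M*_!M'$ are negligible. The dual
$M^\vee$ is the Verdier dual pulled back by $x\mapsto1/x$. We write $\delta_c$
for the skyscraper sheaf at $c$. Thus $\delta_1$ is the unit object and
$\delta_c*M$ is the translate of $M$ by $c$.

Let $\iota\colon\G_m\to\PP^1$ be the inclusion. A complex $M$ is \emph{clean}
if $\iota_!M\to R\iota_*M$ is an isomorphism. Equivalently, its cohomology
sheaves have no nonzero inertia invariants at $0$ and $\infty$. Cleanness
passes to duals, to perverse cohomology sheaves and to their subquotients. For
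a clean perverse sheaf $M$ we put
$$
\omega(M)=H^0_c(\G_{m,\Omega},M).
$$
The other cohomology groups vanish by Artin's theorem. So for a clean complex
$M$ we have
\begin{equation}
\label{eq:clean}
H^i_c(\G_{m,\Omega},M)=\omega(\pH^iM).
\end{equation}

We use three known facts. For the first see~\cite[\S3.9]{GL}
and~\cite[Chapters~3, 4 and~30]{Ka12}. The second is the classification of
hypergeometric sheaves, see~\cite[Th\'eor\`eme~8.6.1]{GL}
and~\cite[Theorem~8.5.3]{Ka90}. The third is in~\cite[Chapter~8]{Ka12}.

\begin{lemma}
\label{lem:known}
\begin{itemize}
\item[\bf i.] If $M$ and $M'$ are clean, so is $M*_!M'$. For a clean perverse
sheaf $M$, the functor $\omega$, with the K\"unneth isomorphism, is a fibre
functor on the Tannakian subcategory generated by $M$.
\item[\bf ii.] Every invertible object of $\cT(\Omega)$ is a translate of an
object coming from $\cT(\F)$. The invertible objects of finite order are the
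$\delta_\zeta$, with $\zeta$ a root of unity.
\item[\bf iii.] Consider a semisimple perverse sheaf on $\G_m$ over a finite
field, pure of weight zero and without negligible constituents. If its
geometric Tannakian group is finite, then it is punctual.
\end{itemize}
\end{lemma}

For a clean perverse sheaf $M$ we denote by $G(M)\subseteq\GL(\omega(M))$ its
Tannakian group. It is reductive if $M$ is semisimple. The direct image
$[n]_*$ under $x\mapsto x^n$ is a tensor functor which preserves cleanness and
commutes with $\omega$. Hence $G([n]_*M)\subseteq G(M)$.

\begin{lemma}
\label{lem:connected}
Let $M$ be a clean semisimple perverse sheaf on $\G_{m,\Omega}$ which comes
from a pure sheaf over a finitely generated field. Then $G([n]_*M)$ is
connected for some $n$ prime to $p$.
\end{lemma}

\begin{proof}
We may twist $M$ to have weight zero. Put $G=G(M)$. Choose a finite sum of
convolution products of copies of $M$ and $M^\vee$ in which every irreducible
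representation of $G/G^0$ occurs, and let $R$ be its largest subobject on
which $G^0$ acts trivially. We represent $R$ by a semisimple perverse sheaf
without negligible constituents. Being canonical, it is defined over the field
of definition of $M$, and it is pure of weight zero.

Every simple constituent of $R*R$ occurs in $R$. By generic base change the
same holds for a general specialisation of $R$ to a finite field. This
specialisation therefore has a finite geometric Tannakian group, and it is
punctual by Lemma~\ref{lem:known}. So $R$ is punctual, that is, a sum of
sheaves $\delta_\zeta$ with $\zeta$ a root of unity.

Let $n$ be a common order of these $\zeta$, prime to $p$. Then $[n]_*R$ is
trivial and $G([n]_*M)\subseteq G^0$. If $G([n]_*M)$ is not connected we
repeat the argument. The process stops, since the groups decrease strictly.
\end{proof}

\subsection{Descent to $\F$}

The base change functor $\cT(\F)\to\cT(k)$ is an exact tensor functor. It
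preserves simple objects, and so it is fully faithful on semisimple objects.
We call a semisimple object of $\cT(k)$ \emph{constant} if it comes from
$\cT(\F)$. Subquotients and duals of constant objects are constant.

\begin{lemma}
\label{lem:descent}
Let $N$ be a simple object of $\cT(k)$ which is not punctual. If $N*N^\vee$ is
constant, then $N$ is a translate of a constant object.
\end{lemma}

\begin{proof}
Let $n$ be the dimension of $N$ in $\cT(k)$. We have
$\det(\delta_a*N)=\delta_{a^n}*\det N$. So by Lemma~\ref{lem:known} we can
translate $N$ in such a way that $\det N$ is constant. We show that $N$ is
then constant.

Let $\Omega$ be an algebraic closure of the fraction field of $k\otimes_\F k$.
The two embeddings of $k$ in $\Omega$ give objects $N_1$ and $N_2$ of
$\cT(\Omega)$. The algebra $N*N^\vee$ comes from $\cT(\F)$ together with its
multiplication, by full faithfulness. Hence $N_1*N_1^\vee$ and $N_2*N_2^\vee$
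are isomorphic algebras.

Apply a fibre functor to the category generated by $N_1$ and $N_2$. By the
Skolem--Noether theorem, our isomorphism of matrix algebras is conjugation by
a linear map which is unique up to a scalar. The line spanned by this map is
stable under the Tannakian group. Thus $N_2\cong D*N_1$ for an invertible
object $D$. Taking determinants, we see that $D$ has finite order. Hence
\begin{equation}
\label{eq:twocopies}
N_2\cong\delta_\zeta*N_1
\end{equation}
for a root of unity $\zeta$.

The two copies of $k$ in $\Omega$ meet in $\F$. So by~\eqref{eq:twocopies} the
singular points of $N$ lie in $\F$. Thus $N$ is the middle extension of a
representation $\rho$ of $\pi_1(U_k)$, for an open set
$U\subseteq\G_{m,\F}$.

Let $Y\to U_k$ be the Galois cover given by a finite quotient of the image of
$\rho$. By~\eqref{eq:twocopies} there is a finite cover $Y'\to U_k$ such that
the second pullback of $Y$ to $\Omega$ is isomorphic to the
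$\zeta$-translate of the first pullback of $Y'$. The cover $Y'$ is defined
over a finitely generated $\F$-algebra $B\subseteq k$. The isomorphism is
defined over a finitely generated extension of the ring $B\otimes_\F k$, so it
persists at the $k$-points of a dense open subset of
$\operatorname{Spec}(B\otimes_\F k)$. This subset contains an $\F$-point of
$\operatorname{Spec}B$, and specialising there shows that $Y$ is defined over
$\F$. Therefore $\rho$ factors through $\pi_1(U)$, as required.
\end{proof}

\subsection{Kummer sheaves and torsion cosets}

We identify $\Z_{(p)}/\Z$ with the group of characters of finite order of the
tame fundamental group of $\G_m$. Given units $u_1,\ldots,u_h$ on a variety
and $s\in(\Z_{(p)}/\Z)^h$, we write $\cL_s$ for the Kummer sheaf attached to
$u_1^{s_1}\cdots u_h^{s_h}$.

\begin{definition}
A statement holds for \emph{general} $s\in(\Z_{(p)}/\Z)^h$ if it holds outside
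a finite union of sets $\{s: v\cdot s=0\}$, with $v\in\Z^h\setminus\{0\}$.
\end{definition}

The next lemma is a variant of the generic vanishing theorem for tori
of~\cite{GL,FFK}. As in~\cite{FFK}, it is proved by means of alterations.

\begin{lemma}
\label{lem:generic}
Let $Y$ be a variety over $\F$, let $P\in D^b_c(Y)$, and let $u_1,\ldots,u_h$
be units on $Y$. For general $s$, the complex $Ru_{1!}(P\otimes\cL_s)$ on
$\G_m$ is clean.
\end{lemma}

\begin{proof}
The assertion is compatible with distinguished triangles and direct summands.
By d\'evissage we may assume that $Y$ is smooth and connected and that $P$ is
a lisse sheaf. If $\alpha\colon Y_1\to Y$ is an alteration with $Y_1$ smooth,
then the trace map shows that $P$ is a direct summand of
$R\alpha_*\alpha^*P$.

So by de Jong's theorem~\cite{dJ} we may assume the following. The variety $Y$
is the complement of a strict normal crossing divisor in a smooth projective
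variety $\overline Y$, the function $u_1$ extends to a morphism
$\overline u\colon\overline Y\to\PP^1$, and $P$ has a lattice which is trivial
modulo $\ell^2$. Then $P$ is tame, and no eigenvalue of its monodromy is a
root of unity other than $1$.

For a component $D$ of $\overline u^{-1}(\{0,\infty\})$ put
$v_D=(\ord_Du_1,\ldots,\ord_Du_h)$. This vector is nonzero. Suppose that
$v_D\cdot s\ne0$ for all $D$. Consider the inclusions
$$
Y\xrightarrow{\ a\ }\overline u^{-1}(\G_m)\xrightarrow{\ b\ }\overline Y.
$$
By proper base change it is enough to show that $Rb_*a_!(P\otimes\cL_s)$
vanishes at each point $y$ lying over $0$ or $\infty$. On the strict
henselisation at $y$, the sheaf $P\otimes\cL_s$ is a successive extension of
products of tame characters of the local coordinates. Let $D$ be a component
through $y$ as above. The character belonging to $D$ is nontrivial, because
$v_D\cdot s\neq0$. The K\"unneth formula now gives the vanishing.
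\end{proof}

\subsection{Galois coinvariants}

Let $Z$ be a smooth connected variety over $\F$ of dimension $d$, with
function field $k_1$. Let $k=\overline{k_1}$ and $\Gamma=\Aut(k/k_1)$. We
denote by $q$ and $\pi$ the projections of $Z\times\G_m$ to $Z$ and to $\G_m$.

\begin{lemma}
\label{lem:coinv}
Let $R\in D^b_c(Z\times\G_m)$, with geometric generic fibre $R_k$ on
$\G_{m,k}$. Suppose that $R_k$ and $R\pi_!R$ are clean, and that $Rq_!R$ has
no cohomology sheaves in positive degree. Then there are a clean perverse
sheaf $Q$ on $\G_{m,\F}$ and a morphism $\pH^0(R_k)\to Q_k$ whose image under
$\omega$ is the projection of $H^0_c(\G_{m,k},R_k)$ onto its
$\Gamma$-coinvariants.
\end{lemma}

\begin{proof}
Put $Q=\pH^{2d}(R\pi_!R)$. Restrict the adjunction map
\begin{equation}
\label{eq:adj}
R\longrightarrow\pi^!R\pi_!R=\pi^*R\pi_!R\,[2d]
\end{equation}
to the geometric generic fibre and apply $\pH^0$. This gives a morphism
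$\pH^0(R_k)\to Q_k$.

Let $\cH=Rq_!R$. Under $Rq_!$, the map~\eqref{eq:adj} becomes the adjunction
map of $\cH$ for $Z\to\operatorname{Spec}\F$. By~\eqref{eq:clean}, the image
of our morphism under $\omega$ is therefore the canonical map from the
geometric generic stalk of $\cH^0$ to $H^{2d}_c(Z,\cH)$. Since $\cH$ lies in
degrees at most $0$, we have $H^{2d}_c(Z,\cH)=H^{2d}_c(Z,\cH^0)$. This group
does not change if we shrink $Z$, and so it is the space of coinvariants of
the stalk.
\end{proof}

\subsection{Vectors with finite orbit}

A vector in a representation of a group $\Gamma$ is \emph{$\Gamma$-finite} if
its orbit is finite. By Jordan's theorem there is an integer $J(r)$ such that
every finite linear group of degree at most $r$ in characteristic zero has an
abelian normal subgroup of index at most $J(r)$.

\begin{lemma}
\label{lem:group}
Let $H$ be a semisimple representation of a group $\Gamma$, of dimension $r$
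over $\Ql$, which contains a nonzero $\Gamma$-finite vector. Let
$G\subseteq\GL(H)$ be a connected reductive group which normalises
$\End_\Gamma(H^{\otimes m})$ for all $m\le J(r)$. Then there is a $G$-stable
subspace $H'\subseteq H$ such that:
\begin{itemize}
\item[\bf i.] $H'$ contains a nonzero $\Gamma$-finite vector;
\item[\bf ii.] for every simple $G$-submodule $W\subseteq H'$, the $G$-module
$\End(W)$ is a subquotient of $\End_\Gamma(H)$.
\end{itemize}
\end{lemma}

\begin{proof}
The $\Gamma$-finite vectors form a subspace on which $\Gamma$ acts through a
finite group. By Jordan's theorem this subspace contains a line whose
$\Gamma$-orbit consists of $m\le J(r)$ lines. Let $x_1,\ldots,x_m$ span these
lines. The product
$x=x_1\cdots x_m\in\operatorname{Sym}^mH\subseteq H^{\otimes m}$ spans a
$\Gamma$-stable line. As $H^{\otimes m}$ is semisimple,
$\End_\Gamma(H^{\otimes m})$ contains a projector onto this line.

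Let $\Delta\subseteq\GL(H)$ be the algebraic group of elements whose action on
$H^{\otimes m}$ commutes with $\End_\Gamma(H^{\otimes m})$. It contains the
image of $\Gamma$, it is normalised by $G$, and it preserves the line spanned
by $x$. By unique factorisation in the symmetric algebra, $x_1$ is an
eigenvector of $\Delta^0$. Let $H'$ be the span of all eigenvectors of
$\Delta^0$. It is stable under $\Delta$ and $G$, and it satisfies~{\bf i}.

Let $\Delta'$ and $G'$ be the images of $\Delta$ and $G$ in $\GL(H')$. The
identity component $T$ of $\Delta'$ is a torus. Since $G'$ is connected and
normalises $\Delta'$, it acts trivially on $T$ and on $\Delta'/T$. Hence for
$\gamma\in\Delta'$ the map $g\mapsto g\gamma g^{-1}\gamma^{-1}$ is a
homomorphism $G'\to T$, and it is trivial on the derived group. Thus
$G^{\rm der}$ commutes with $\Gamma$ on $H'$.

The linear span of the image of $G^{\rm der}$ in $\End(H')$ therefore lies in
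$\End_\Gamma(H')$. A simple $G$-submodule $W\subseteq H'$ is simple for
$G^{\rm der}$, so this span maps $G$-equivariantly onto $\End(W)$. Finally,
since $H$ is semisimple under $\Gamma$, the space $\End_\Gamma(H')$ is a
quotient of the $G$-submodule of $\End_\Gamma(H)$ formed by the elements which
preserve $H'$. This proves~{\bf ii}.
\end{proof}

\subsection{Points and cohomology classes}
\label{sec:points}

Suppose that $k=\overline{k_1}$, where $k_1$ is finitely generated over $\F$.
Suppose also that $C$, $A$ and representatives of a basis of the free group
$\Lambda/k^*$ are defined over $k_1$. Put $\Gamma=\Aut(k/k_1)$ and
$$
X=(\Lambda/k^*)\otimes\Z_{(p)}/\Z.
$$
Each $s\in X$ gives a Kummer character $\cL_s$ of the absolute Galois group of
$K_1=k_1(C)$. Let $V_A$ be the Tate module of $A$ with coefficients in $\Ql$,
and let $j$ be the inclusion of the generic point of $C$. We define
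$$
H_s=H^1\bigl(C_k,\,j_*(V_A\otimes\cL_s)\bigr)
$$
and
$$
\Sigma=\{s\in X: H_s\text{ contains a nonzero $\Gamma$-finite vector}\}.
$$
The set $\Sigma$ does not change under finite extensions of $k_1$.

\begin{lemma}
\label{lem:points}
For every finite subextension $L$ of $K_\Lambda/K$ we have
$$
r(A,L)\le\sum_{s\in\Sigma}\dim H_s.
$$
\end{lemma}

\begin{proof}
We may assume that $L=k(C')$ is defined over $k_1$. The group
$\Tr_{L/k}(A)(k)$ is divisible, and the quotient of $A(L)$ by it is finitely
generated. So the Kummer map embeds this quotient, tensored with $\Ql$, in
$H^1(U',V_A)$, for a suitable dense open set $U'\subseteq C'$. The points of
$A$ over the henselisation of $L$ at any place have an $\ell$-divisible
subgroup of finite index. Hence the image lies in $H^1(C',j_*V_A)$.

This space is the direct sum of groups $H_s$, one for each character of
$\Gal(L/K)$, compatibly with the action of an open subgroup of $\Gamma$. Every
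point of $A(L)$ is defined over a finite extension of the constant field, so
its class is $\Gamma$-finite. The bound follows.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

The ranks $r(A,L)$ do not change under an extension of the algebraically
closed constant field~\cite[\S7]{Co}. We may therefore assume that we are in
the situation of Section~\ref{sec:points}. We freely replace $k_1$ by finite
extensions. By Lemma~\ref{lem:points}, the set $\Sigma$ is infinite.

\medskip
\noindent\emph{Step 1: a minimal coset.}
Choose a direct summand $\Lambda'$ of $\Lambda/k^*$, of the least possible
rank $h$, such that some coset
$s_0+\Lambda'\otimes\Z_{(p)}/\Z$ contains infinitely many elements of
$\Sigma$. Clearly $h\ge1$. Let $f_1,\ldots,f_h\in K_1\cap\Lambda$ be monomials
in the chosen representatives which give a basis of $\Lambda'$. We use them to
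identify $\Lambda'\otimes\Z_{(p)}/\Z$ with $(\Z_{(p)}/\Z)^h$.

For $v\ne0$ the set $\{s:v\cdot s=0\}$ is a finite union of cosets of the
above kind, of rank $h-1$. By minimality it contains only finitely many $s$
with $s_0+s\in\Sigma$. Consequently:
\begin{equation}
\label{eq:general}
\begin{minipage}{0.8\textwidth}
any statement which holds for general $s$ holds for some $s$ with
$s_0+s\in\Sigma$.
\end{minipage}
\end{equation}

\medskip
\noindent\emph{Step 2: a perverse sheaf on $\G_m$.}
Put $V=V_A\otimes\cL_{s_0}$ and $f=f_1$. Let $C^\circ\subset C$ be the
complement of the zeros and poles of $f_1,\ldots,f_h$. On $C^\circ$ put
$\cF=j_*V$ and $\cF'=j_*V^\vee$.

By the semistable reduction theorem there is an integer $e\ge1$, depending
only on $\ell$, $\dim A$ and the order of $s_0$, such that all eigenvalues of
local monodromy on $V$ are $e$-th roots of unity. For general $s$ we have
\begin{equation}
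\label{eq:ramified}
e\sum_{i=1}^h s_i\ord_x f_i\ne0\qquad\text{for all }x\in C\setminus C^\circ.
\end{equation}
Then $V\otimes\cL_s$ has no inertia invariants or coinvariants at these
points. It follows that
$$
M=f_!(\cF\otimes\cL_s)[1]
$$
is the restriction to $\G_m$ of the direct image of $j_*(V\otimes\cL_s)[1]$
under the finite map $f\colon C\to\PP^1$. So $M$ is a clean pure perverse
sheaf on $\G_{m,k_1}$ with no punctual constituents. We have
$$
M^\vee=(1/f)_!(\cF'\otimes\cL_{-s})[1],\qquad \omega(M_k)=H_{s_0+s}.
$$
We write $H$ for the last space. Its dimension $r=-\chi_c(C^\circ,\cF)$ does
not depend on $s$, by the Grothendieck--Ogg--Shafarevich formula.

Both $V\otimes\cL_s$ and $H$ extend to pure lisse sheaves on smooth varieties
over a finite field~\cite[3.2.3]{De}. By~\cite[3.4.1]{De} they are semisimple
representations of $\Gal(\overline{K}/K_1)$ and of $\Gamma$, respectively. The
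first remains semisimple on the normal subgroup $\Gal(\overline K/K)$, so
$M_k$ is semisimple.

\medskip
\noindent\emph{Step 3: the Galois invariants are constant.}
We claim that for general $s$ and all $m\le J(r)$,
\begin{equation}
\label{eq:constant}
\End_\Gamma(H^{\otimes m})=\omega(I_m)
\end{equation}
for a constant subobject $I_m$ of $M_k^{*m}*(M_k^\vee)^{*m}$.

Choose a smooth connected variety $Z$ over $\F$ with function field $k_1$, and
a family $\cC^\circ\to Z$ with generic fibre $C^\circ$. After extending $k_1$
and shrinking $Z$, we may assume the following.
\begin{itemize}
\item The family $\cC^\circ$ is the complement of disjoint sections in a
smooth projective family of connected curves, and the $f_i$ are units on it.
\item The sheaves $\cF$ and $\cF'$ extend to constructible sheaves on
$\cC^\circ$.
\item On an open set which meets every fibre, $A$ extends to an abelian
scheme, $\cL_{s_0}$ is lisse, and $\cF$, $\cF'$ are the corresponding lisse
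sheaves.
\end{itemize}
These choices do not depend on $s$. The orders of the $f_i$ along the sections
are the same on all fibres, and so is the integer $e$.
Thus~\eqref{eq:ramified} implies that $\cF\otimes\cL_s$ and
$\cF'\otimes\cL_{-s}$ have vanishing $H^2_c$ on every geometric fibre.

Let $Y$ be the fibre product of $2m$ copies of $\cC^\circ$ over $Z$. On $Y$
consider the complex and the units
$$
P=(\cF^{\boxtimes m}\boxtimes\cF'^{\,\boxtimes m})[2m],\qquad
u_i=\frac{f_i(x_1)\cdots f_i(x_m)}{f_i(y_1)\cdots f_i(y_m)}.
$$
Let $\phi\colon Y\to Z\times\G_m$ be given by the projection and $u_1$, and
put $R=R\phi_!(P\otimes\cL_s)$. We check the hypotheses of
Lemma~\ref{lem:coinv}.

The complex $R_k$ is the $!$-convolution of $m$ copies of $M_k$ and $m$ copies
of $M_k^\vee$, so it is clean by Lemma~\ref{lem:known}. The complex
$R\pi_!R=Ru_{1!}(P\otimes\cL_s)$ is clean for general $s$, by
Lemma~\ref{lem:generic}. By the K\"unneth formula and the vanishing of
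$H^2_c$, the complex $Rq_!R$ is a tensor product of complexes in degrees at
most $0$.

Lemma~\ref{lem:coinv} now gives a morphism in $\cT(k)$
$$
M_k^{*m}*(M_k^\vee)^{*m}\longrightarrow Q_k
$$
which $\omega$ takes to the projection of $\End(H^{\otimes m})$ onto its
coinvariants. It is an epimorphism, as $\omega$ is exact and faithful. Hence
$Q_k$ is semisimple in $\cT(k)$, and it is constant. The source is self-dual,
so $I_m=Q_k^\vee$ satisfies~\eqref{eq:constant}. Only finitely many $m$ are
involved, and the claim follows.

\medskip
\noindent\emph{Step 4: a constant summand.}
By~\eqref{eq:general} we can fix $s$ with $s_0+s\in\Sigma$ for
which~\eqref{eq:ramified} and~\eqref{eq:constant} hold. Replacing $f$ by $f^n$
replaces $M$ by $[n]_*M$. This changes neither the representation $H$ of
$\Gamma$ nor the validity of~\eqref{eq:constant}. So by
Lemma~\ref{lem:connected} we may assume that the reductive group $G=G(M_k)$ is
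connected.

By~\eqref{eq:constant}, $G$ normalises $\End_\Gamma(H^{\otimes m})$ for
$m\le J(r)$. Let $H'$ be the subspace given by Lemma~\ref{lem:group}, and let
$N$ be a simple summand of $M_k$ such that $\omega(N)$ occurs in the
$G$-module $H'$. Then $N*N^\vee$ is a subquotient of $I_1$, so it is constant.
By Lemma~\ref{lem:descent},
$$
N\cong\delta_c*N_0
$$
for some $c\in k^*$ and some simple perverse sheaf $N_0$ on $\G_{m,\F}$.

Extend $k_1$ so that it contains the numbers $c$ for all these $N$. Then each
of them is defined over $k_1$, and $\Gamma$ acts trivially on
$\omega(N)=\omega(N_0)$. The $N$-isotypic component of $M_k$ is $N\otimes W_N$,
where $W_N=\Hom(N,M_k)$ is a representation of $\Gamma$. Now $H'$ lies in the
sum of the spaces $\omega(N)\otimes W_N$, and it contains a nonzero
$\Gamma$-finite vector. Hence some $W_N$ contains one. After a further finite
extension of $k_1$ we obtain a nonzero morphism
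\begin{equation}
\label{eq:morphism}
\delta_c*N_0\longrightarrow M
\end{equation}
of perverse sheaves on $\G_{m,k_1}$.

\medskip
\noindent\emph{Step 5: a factor of $A$.}
Put $g=f/c$, a nonconstant element of $\Lambda$. The sheaf $N_0$ is simple and
not punctual, so~\eqref{eq:morphism} is nonzero at the generic point. There
the source is a representation of the absolute Galois group of $k_1(g)$ which
factors through that of $\F(g)$. The target is the representation induced from
$V_A\otimes\cL_{s_0+s}$.

Let $K'\subseteq K_\Lambda$ be the finite extension of $K_1$ cut out by
$\cL_{s_0+s}$, and let $F$ be the algebraic closure of $\F(g)$ in
$\overline K$. By Frobenius reciprocity, $V_A$ has a nonzero vector fixed by
the absolute Galois group of $K'F$. So $A(K'F)$ has infinite torsion. The
extension $K'F/F$ is finitely generated, and the Lang--N\'eron theorem gives
$\Tr_{K'F/F}(A)\ne0$.

Let $K_0=K'\cap F$. This field is finite over $\F(g)$, and $K'/K_0$ is a
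primary extension. The trace commutes with base change up to
isogeny~\cite[\S6]{Co}. Therefore $B=\Tr_{K'/K_0}(A)$ is nonzero, and the
canonical map $B_{K'}\to A_{K'}$ shows that $A_{K_\Lambda}$ has a factor over
$K_0$. \qed

\subsection{Proof of Theorem~\ref{thm:line}}
\label{sec:line}

Suppose that the ranks are unbounded. Then they are unbounded for $n$ prime to
$p$, and we apply Theorem~\ref{thm:main} with $\Lambda=k^*t^{\Z}$. For some
$n$ prime to $p$ we obtain a subfield $K_0\subseteq k(t^{1/n})$, finite over
$\F(g)$, an abelian variety $B/K_0$, and a nonzero homomorphism $B\to A$ over
$k(t^{1/n})$.

We can choose a constant multiple $u$ of $t^{1/n}$ such that $g$ is a power of
$u$. As $\F(u)$ is algebraically closed in $k(u)$, we have
$K_0\subseteq\F(u)$. Write $u^n=ct$, and let $B'$ be the Weil restriction of
$B_{\F(u)}$ to $\F(ct)$. Then
$$
\Hom_{k(t)}(B',A)=\Hom_{k(u)}(B,A)\ne0,
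$$
contrary to the hypothesis. \qed

\subsection{Proof of Corollary~\ref{cor:elliptic}}

Suppose that $E$ has a factor over $\F(ct)$. Then $E_0=\Tr_{k(t)/\F(ct)}(E)$
is an elliptic curve. The extension $k(t)/\F(ct)$ is regular, so the isogeny
$E_0\to E$ has infinitesimal kernel~\cite[\S6]{Co}. Hence $E$ is a Frobenius
twist of $E_0$ and is defined over $\F(ct)$, which is excluded.

Thus Theorem~\ref{thm:line} applies, and the rank attains its maximum over
some field $L=k(t^{1/n})$ with $p\nmid n$. All fields in the tower have genus
zero, so by~\cite{Le} the torsion of $E$ over the tower is finite, say of
exponent $a$. Every point $P$ over the tower has a nonzero multiple in $E(L)$.
So $\sigma P-P$ is torsion for each automorphism $\sigma$ of the tower over
$L$, and $aP\in E(L)$. Multiplication by $a$ thus maps our group to the
finitely generated group $E(L)$ with finite kernel.

Finally, if $E$ is defined over $\F(ct)$, then its points of bad reduction in
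$k^*$ lie in $c^{-1}\F^*$, and their ratios are algebraic. \qed

\subsection{Proof of Corollary~\ref{cor:criteria}}

The field $K_0$ in Theorem~\ref{thm:main} has transcendence degree one over
$\F_p$, which gives~{\bf i}. If an elliptic curve $A$ has a factor over $K_0$,
then it is geometrically isogenous to a curve over $\overline{K_0}$. So $j(A)$
is algebraic over $\F_p(g)$, which gives~{\bf ii}. \qed

\section{Final Comments and Questions}

\subsection{Finite constant fields}

The example~\eqref{eq:Legendre} shows that the exception in
Theorems~\ref{thm:line} and~\ref{thm:main} cannot be removed. We do not claim
a converse, since some curves over $\F(t)$ do have bounded rank in the
tower~\cite{Be11,Ul07}. Our argument gives no information about such curves,
because the group $\Gamma$ is then trivial. What remains of Ellenberg's
question for the tower $k(t^{1/n})$ is the following.

\begin{problem}
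Characterise the elliptic curves over $\overline{\F}_p(t)$ whose rank over the
fields $\overline{\F}_p(t^{1/n})$ is bounded.
\end{problem}

\subsection{Other abelian towers}

When $C$ has positive genus, the fields $K_\Lambda$ do not exhaust the tame
abelian extensions with a given branch locus. Lemma~\ref{lem:generic} has no
immediate analogue for the unramified characters of $C$, since it detects
exceptional characters by their local monodromy. Artin--Schreier towers, in
which unbounded ranks also occur over finite fields~\cite{PU}, are not covered
either.

\begin{problem}
Extend Theorem~\ref{thm:main} to the maximal abelian extension of $K$
unramified outside a finite set of places.
\end{problem}

\begin{thebibliography}{99}

\bibitem{Be08} L. Berger, Towers of surfaces dominated by products of curves
and elliptic curves of large rank over function fields, \emph{J. Number
Theory} \textbf{128} (2008), 3013--3030.

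\bibitem{Be11} L. Berger, Elliptic curves with bounded ranks in function field
towers, arXiv:1105.6083.

\bibitem{Co} B. Conrad, Chow's $K/k$-image and $K/k$-trace, and the
Lang--N\'eron theorem, \emph{Enseign. Math.} \textbf{52} (2006), 37--108.

\bibitem{dJ} A. J. de Jong, Smoothness, semi-stability and alterations,
\emph{Publ. Math. IH\'ES} \textbf{83} (1996), 51--93.

\bibitem{De} P. Deligne, La conjecture de Weil. II, \emph{Publ. Math. IH\'ES}
\textbf{52} (1980), 137--252.

\bibitem{DT} P. Dolce and F. Tropeano, Mordell--Weil groups over unramified
abelian extensions of function fields, arXiv:2612.22835.

\bibitem{El} J. S. Ellenberg, Selmer groups and Mordell--Weil groups of
elliptic curves over towers of function fields, \emph{Compos. Math.}
\textbf{142} (2006), 1215--1230.

\bibitem{FFK} A. Forey, J. Fres\'an and E. Kowalski, Arithmetic Fourier
transforms over finite fields: generic vanishing, convolution, and
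equidistribution, arXiv:2109.11961.

\bibitem{GL} O. Gabber and F. Loeser, Faisceaux pervers $\ell$-adiques sur un
tore, \emph{Duke Math. J.} \textbf{83} (1996), 501--606.

\bibitem{JKLM} A. Javanpeykar, T. Kr\"amer, C. Lehn and M. Maculan, The
monodromy of families of subvarieties on abelian varieties, arXiv:2210.05166.

\bibitem{Ji} C. Ji, Convolution monodromy groups and the Shafarevich
conjecture for hypersurfaces in tori, arXiv:2408.08482.

\bibitem{Ka90} N. M. Katz, \emph{Exponential sums and differential equations},
Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem{Ka12} N. M. Katz, \emph{Convolution and equidistribution: Sato--Tate
theorems for finite-field Mellin transforms}, Ann. of Math. Stud. 180,
Princeton Univ. Press, 2012.

\bibitem{LS} B. Lawrence and W. Sawin, The Shafarevich conjecture for
hypersurfaces in abelian varieties, arXiv:2004.09046.

\bibitem{Le} M. Levin, On the group of rational points on elliptic curves over
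function fields, \emph{Amer. J. Math.} \textbf{90} (1968), 456--462.

\bibitem{PR} R. Pink and D. Roessler, On $\psi$-invariant subvarieties of
semiabelian varieties and the Manin--Mumford conjecture, \emph{J. Algebraic
Geom.} \textbf{13} (2004), 771--798.

\bibitem{PU} R. Pries and D. Ulmer, Arithmetic of abelian varieties in
Artin--Schreier extensions, \emph{Trans. Amer. Math. Soc.} \textbf{368}
(2016), 8553--8595.

\bibitem{Si00} J. H. Silverman, A bound for the Mordell--Weil rank of an
elliptic surface after a cyclic base extension, \emph{J. Algebraic Geom.}
\textbf{9} (2000), 301--308.

\bibitem{Si04} J. H. Silverman, The rank of elliptic surfaces in unramified
abelian towers, \emph{J. Reine Angew. Math.} \textbf{577} (2004), 153--169.

\bibitem{TS} J. Tate and I. R. Shafarevich, The rank of elliptic curves,
\emph{Dokl. Akad. Nauk SSSR} \textbf{175} (1967), 770--773.

\bibitem{Ul02} D. Ulmer, Elliptic curves with large rank over function fields,
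\emph{Ann. of Math.} \textbf{155} (2002), 295--315.

\bibitem{Ul07} D. Ulmer, Jacobi sums, Fermat Jacobians, and ranks of abelian
varieties over towers of function fields, \emph{Math. Res. Lett.} \textbf{14}
(2007), 453--467.

\bibitem{Ul14} D. Ulmer, Explicit points on the Legendre curve, \emph{J.
Number Theory} \textbf{136} (2014), 165--194.

\end{thebibliography}

\end{document}
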